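\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\arabic{section}.\arabic{subsection}}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\OO}{O}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
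\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{The curl spectrum determines a three-manifold up to a compact set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the closed oriented Riemannian $3$-manifolds with a given $\curl$ spectrum form a compact set in the smooth topology.
In particular, they belong to finitely many diffeomorphism types.
No bound on curvature, diameter or injectivity radius is assumed, and only the moduli of the eigenvalues, the electromagnetic frequencies, are used.
One ingredient is a one-sided almost-Schur inequality which holds on every closed $3$-manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed oriented Riemannian $3$-manifold.
The standing electromagnetic waves in $M$ come from the eigenforms of $\curl=*d$ on $1$-forms, and their frequencies are the moduli of the nonzero eigenvalues.
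B\"ar \cite{B} set up the spectral theory of this operator in all odd dimensions.
In dimension $3$ his Weyl law and his formula for $\zeta(0)$ show that the frequencies determine the volume and the first Betti number.
Bracchi, Capoferri and Vassiliev \cite{BCV} computed further Weyl coefficients, which add the total scalar curvature and the $L^2$-norm of the trace-free Ricci tensor $E$.

How much do all the frequencies together determine?
They do not determine $M$, because Sunada's construction \cite{Su} applies to $\curl$.
The natural question, going back to Osgood, Phillips and Sarnak \cite{OPS}, is whether isospectral sets are compact.

For the Laplacian on functions this question has a long history.
It was answered for surfaces in \cite{OPS}, and within a conformal class on a $3$-manifold by Chang and Yang \cite{CY}.
Anderson \cite{A1} and Brooks, Perry and Petersen \cite{BPP} proved compactness in dimension $3$ under a noncollapsing hypothesis.
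Zhou \cite{Z} proved it in all dimensions under a curvature bound, using the heat trace to detect collapse.
Recently Li, Wu and Zhou \cite{LWZ} settled the three-dimensional case without any hypothesis.

We prove the unconditional statement for $\curl$:
\emph{the electromagnetic frequencies determine a closed oriented $3$-manifold up to a set which is compact in the smooth topology.}
To our knowledge no compactness theorem for the $\curl$ spectrum was known, even a conditional one.

The scalar spectrum is not part of our data, and its two basic features are missing.
First, its second heat invariant bounds the full curvature tensor in $L^2$.
For $\curl$ this invariant is $\frac15\int|E|^2$, and all higher ones vanish in constant curvature.
So we start without any integral bound on the curvature, and small regions of very negative curvature have to be ruled out.
Second, a short geodesic loop always increases the scalar heat trace.
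For $\curl$ a loop with holonomy angle $\theta$ has the weight $2\cos\theta$, so different loops can cancel.

We overcome both problems with two inequalities for one quantity.
Put $\sigma=\min\{1,\|\Rm\|_\infty^{-1/2}\}$, let $\rho(x)$ be the size of the largest controlled chart at $x$, and let $W_\alpha=\int_M\rho^{-3-\alpha}$.
On an isospectral set we show
$$
c\,\sigma^{-\beta}\le W_\alpha\le C_\delta\,\sigma^{-(1+\alpha)(1+\delta)} .
$$
The left inequality holds for small $\sigma$ and every $\alpha>1$, with some $\beta>1+\alpha$.
It says that large curvature forces a much thinner neck somewhere.
The right one holds for every $\delta>0$ and a suitable $\alpha$ slightly larger than $1$.
It says that the iterates of a short closed geodesic outweigh its negative contribution.
Together the two inequalities bound $\sigma$ and $\rho$ from below.

The paper is organized as follows.
In Sec.~\ref{sec:heat}, we state the theorem and extract derivative estimates from the heat invariants.
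In Sec.~\ref{sec:scal}, we prove a one-sided version of the almost-Schur lemma of De Lellis and Topping \cite{DT} which needs no curvature assumption.
In Sec.~\ref{sec:neck}, we use it, together with stable minimal surfaces, to find the thin neck.
Sec.~\ref{sec:trace} contains estimates for a localized trace, which we evaluate on flat manifolds in Sec.~\ref{sec:flat}.
In Sec.~\ref{sec:proof}, we prove the upper bound for $W_\alpha$ and conclude.

\section{Heat invariants}\label{sec:heat}

\subsection{Notation and main theorem}
Throughout, $(M,g)$ is a smooth, closed, connected and oriented Riemannian $3$-manifold.
We write $\Rm$ for the curvature tensor, $S$ for the scalar curvature and $E=\Ric-\frac13Sg$.
Recall that $\Rm$ is a linear function of $S$ and $E$.
The nonnegative Hodge Laplacian on $p$-forms is $\Delta_p$.
Integrals are taken over $M$ unless indicated otherwise.
The \emph{frequency spectrum} of $M$ consists of the moduli of the nonzero eigenvalues of $\curl$, with multiplicities.

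\begin{theorem}\label{thm:main}
Let $\I$ be the set of all $(M,g)$ with a given frequency spectrum.
Then every sequence in $\I$ has a subsequence $(M_i,g_i)$ for which there are $(M,g)\in\I$ and orientation preserving diffeomorphisms $\Psi_i:M\to M_i$ with $\Psi_i^*g_i\to g$ in $C^\infty$.
In particular, $\I$ contains only finitely many diffeomorphism types.
The same is true if the nonzero eigenvalues of $\curl$ are prescribed with their signs.
\end{theorem}

From now on we fix $\I\ne\emptyset$.
Positive constants $c$ and $C$ may depend on $\I$ and on auxiliary exponents, but never on $M\in\I$.
A constant is \emph{universal} if it depends on neither.

\subsection{The coefficients}
The nonzero spectrum of $\Delta_1$ consists of that of $\Delta_0$ and the squared frequencies \cite[Sec.~III]{B}.
Hence, summing over the eigenvalues of $\curl$,
$$
\sum_{\lambda\ne0}e^{-t\lambda^2}+b_1(M)-1=\tr e^{-t\Delta_1}-\tr e^{-t\Delta_0}\sim(4\pi t)^{-3/2}\sum_{k\ge0}a_kt^k .
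$$
The right side has no constant term.
Thus $b_1$ and all $a_k$ are constant on $\I$.

We recall the leading terms of the heat coefficients \cite{BGO,Av}.
For $\nabla^*\nabla+Q$ on a bundle with curvature $\Omega$, and for $k=m+2\ge2$, the coefficient of $(4\pi t)^{-3/2}t^k$ is
\begin{multline*}
\frac{(-1)^kk!}{2(2k+1)!}\int\tr\Big\{(k^2-k-1)|\nabla^mS|^2+2|\nabla^m\Ric|^2-4(2k+1)(k-1)\nabla^mS\cdot\nabla^mQ\\
+2(2k+1)\nabla^m\Omega_{ij}\cdot\nabla^m\Omega_{ij}+4(4k^2-1)\nabla^mQ\cdot\nabla^mQ\Big\}
\end{multline*}
up to terms which are at least cubic in the curvatures and their derivatives.
On $1$-forms $Q=\Ric$ and $\tr\nabla^m\Omega_{ij}\cdot\nabla^m\Omega_{ij}=|\nabla^mS|^2-4|\nabla^m\Ric|^2$.
With $n_k=k(k-1)$ we obtain
\begin{equation}\label{eq:ak}
a_k\equiv\frac{(-1)^kk!}{2(2k+1)!}\int\Big\{(16n_k-8)\Big(|\nabla^mE|^2-\frac1{24}|\nabla^mS|^2\Big)+|\nabla^mS|^2\Big\}.
\end{equation}
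Here $\equiv$ means equality up to the integral of a universal combination of complete contractions of
\begin{equation}\label{eq:mono}
\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_q}\Rm,\qquad q\ge3,\quad \textstyle\sum_i(j_i+2)=2k.
\end{equation}
The first three coefficients are
\begin{equation}\label{eq:a012}
a_0=2\vol(M),\qquad a_1=-\frac23\int S,\qquad a_2=\frac15\int|E|^2,
\end{equation}
in agreement with \cite{BCV}.
After a common rescaling we may and will assume that all $M\in\I$ have volume $1$.

On the round $S^3$ the eigenvalues are $\pm j$ with $j\ge2$ and multiplicity $j^2-1$ \cite[Sec.~VI]{B}.
The trace above is then $\sum_{j\in\Z}(j^2-1)e^{-tj^2}$, and Poisson summation gives $a_k(S^3)=0$ for $k\ge2$.

\subsection{Derivatives of the curvature}
We adapt the usual bootstrap \cite{A1,BPP,Z} so that it does not involve $\int S^2$.

\begin{lemma}\label{lem:boot}
Let $|\Rm|\le1$.
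For $j\ge1$ and even $p\ge2$ we have
$$
\int|\nabla^j\Rm|^p\le C_{j,p}\sum_{k=2}^{2+jp/2}|a_k|,
$$
where $C_{j,p}$ depends only on $j$ and $p$.
\end{lemma}

\begin{proof}
Hamilton's inequality \cite[Cor.~12.6]{H1} gives
\begin{equation}\label{eq:Ham}
\int|\nabla^j\Rm|^{2s/j}\le C_s\int|\nabla^s\Rm|^2,\qquad1\le j\le s.
\end{equation}
It is therefore enough to treat $p=2$.
We use induction on $j=m=k-2$.

Let $A=E+\frac1{12}Sg$ be the Schouten tensor and $\mathrm{Co}_{ijl}=\nabla_iA_{jl}-\nabla_jA_{il}$.
Integration by parts and $\operatorname{div}A=\frac14dS$ yield
\begin{equation}\label{eq:Cotton}
\frac12\int|\nabla^{m-1}\mathrm{Co}|^2\equiv\int\Big(|\nabla^mE|^2-\frac1{24}|\nabla^mS|^2\Big).
\end{equation}
By \eqref{eq:ak} and \eqref{eq:Cotton}, $\int|\nabla^m\Rm|^2$ is bounded by a multiple of $|a_k|$ and of the errors in these two formulas.

The terms \eqref{eq:mono} without derivatives add up to an invariant polynomial in $S$ and $E$.
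Its part linear in $E$ vanishes because $E$ is trace-free.
The coefficient of $S^k$ vanishes because both sides of \eqref{eq:ak} and of \eqref{eq:Cotton} are zero on $S^3$.
So these terms are bounded by $C|E|^2$.

Every other term has $\sum j_i=2s$ with $1\le s\le m-1$.
After integrating by parts we may assume that all $j_i\le s$.
H\"older's inequality and \eqref{eq:Ham} then bound its integral by $C\int|\nabla^s\Rm|^2$, to which the induction hypothesis applies.
\end{proof}

For $M\in\I$ we put
$$
\sigma=\min\{1,\|\Rm\|_\infty^{-1/2}\},\qquad\hat g=\sigma^{-2}g,\qquad v(x)=\sigma^{-3}\vol B(x,\sigma).
$$
Then $\hat g$ has $|\Rm|\le1$, and $v(x)$ is the volume of its unit ball at $x$.
Volume doubling and Buser's Poincar\'e inequality \cite{Bu} imply Morrey's inequality for $\hat g$ in the form
\begin{equation}\label{eq:Morrey}
\osc_{B(x,1)}f\le C_p\,v(x)^{-1/p}\|df\|_{L^p},\qquad p>3,
\end{equation}
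see \cite[Thm.~5.1]{HK}.
We have $|a_k(\hat g)|=\sigma^{2k-3}|a_k(g)|\le C\sigma$ for $k\ge2$.
Applying \eqref{eq:Morrey} to the norms of tensors and using Lemma~\ref{lem:boot}, we get the following.

\begin{corollary}\label{cor:pointwise}
Let $M\in\I$, let $j\ge1$ and let $p\ge4$ be even.
With respect to $\hat g$,
$$
|\nabla^j\Rm|\le C(\sigma/v)^{1/p}\qquad\text{and}\qquad|E|\le C(\sigma/v)^{1/4}.\qed
$$
\end{corollary}

\section{The scalar curvature}\label{sec:scal}

Let $\bar S$ be the mean value of $S$.
De Lellis and Topping \cite{DT} proved $\int(S-\bar S)^2\le24\int|E|^2$ for $\Ric\ge0$ by applying the Bianchi and Bochner identities to the solution of a Poisson equation.
A nonlinear equation gives a substitute which holds in general.

\begin{theorem}\label{thm:Schur}
Let $M$ be any closed connected Riemannian $3$-manifold and let $\kappa\ge0$ satisfy $\kappa>\bar S$.
Then there is a smooth function $\mu>0$ with $\mu\le\kappa-\min S$ and
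$$
\int\Big((S-\kappa+\mu)^2+|d\log\mu|^4+\frac{|d\mu|^2}{\mu}\Big)\le C\int|E|^2,
$$
where $C$ is universal.
\end{theorem}

\begin{proof}
The lowest eigenvalue of $\Delta_0+S-\kappa$ is at most $\bar S-\kappa<0$.
Hence a small multiple of its positive eigenfunction is a subsolution of
$$
\Delta_0\mu+(S-\kappa)\mu+\mu^2=0,
$$
and a large constant is a supersolution.
So there is a smooth solution $\mu>0$.
The maximum principle gives $\mu\le\kappa-\min S$.

Put $f=-\log\mu$ and $\ell=\tr\nabla^2f$, and let $H$ be the trace-free Hessian of $f$.
The equation becomes
\begin{equation}\label{eq:f}
S-\kappa+\mu=|df|^2-\ell .
\end{equation}
We abbreviate
$$
A=\int\ell^2,\quad U=\int|H|^2,\quad Q=\int|df|^4,\quad P=\int\mu|df|^2,\quad Y=\int\ell\,|df|^2.
$$
Since $dS=6\operatorname{div}E$, we have $\int S\ell=6\int\langle E,H\rangle$.
Moreover $\int\mu\ell=P$.
Multiplying \eqref{eq:f} by $\ell$ therefore gives
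\begin{equation}\label{eq:id1}
A+P=Y-6\int\langle E,H\rangle .
\end{equation}
Bochner's formula reads $U=\frac23A-\frac13\int S|df|^2-\int E(\nabla f,\nabla f)$.
By \eqref{eq:f} and $\kappa\ge0$ we have $\int S|df|^2\ge Q-Y-P$.
Together with \eqref{eq:id1} this shows
\begin{equation}\label{eq:id2}
U+\tfrac13Q\le\tfrac23(A+P)+\tfrac13Y+\|E\|_{L^2}Q^{1/2}\le Y+\|E\|_{L^2}\big(4U^{1/2}+Q^{1/2}\big).
\end{equation}
Finally, $\operatorname{div}(|df|^2\nabla f)=\frac53\ell|df|^2+2H(\nabla f,\nabla f)$ and $|H(\nabla f,\nabla f)|\le\sqrt{2/3}\,|H||df|^2$.
Thus
$$
Y\le\tfrac65\sqrt{\tfrac23}\sqrt{UQ}\le\sqrt{UQ}\le\tfrac{\sqrt3}2\big(U+\tfrac13Q\big).
$$
We can absorb $Y$ in \eqref{eq:id2} and find $U+Q\le C\int|E|^2$.
By \eqref{eq:id1} the same bound holds for $A+P$, and \eqref{eq:f} completes the proof.
\end{proof}

\begin{remark}
Letting $\kappa$ decrease to $\max\{\bar S,0\}$ we obtain
$$
\int\big(S-\max\{\bar S,0\}\big)_+^2\le C\int|E|^2
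$$
on every closed connected $3$-manifold, with a universal constant.
\end{remark}

For $M\in\I$ we take $\kappa=|\bar S|+1$, which is constant on $\I$ by \eqref{eq:a012}.

\begin{corollary}\label{cor:mu}
For $M\in\I$ we have $\mu\le C\sigma^{-2}$ and
$$
\int\big((S+\mu)^2+|d\log\mu|^4+\mu+|d\mu|\big)\le C,\qquad\int|\Rm|^2\le C\sigma^{-2}.
$$
\end{corollary}

\begin{proof}
Use $\int\mu\le\|S+\mu\|_{L^2}-\int S$ and $(\int|d\mu|)^2\le\int\mu\cdot\int|d\mu|^2/\mu$.
For the last estimate note that $\int\mu^2\le\max\mu\cdot\int\mu$.
\end{proof}

\section{Thin necks}\label{sec:neck}

\subsection{The regularity radius}
Let $B_s\subset\R^3$ be the open ball of radius $s$ about $0$ and let $g_0$ be the Euclidean metric.

\begin{definition}
A \emph{chart of size $s$} at $x\in M$ is a smooth embedding $\psi:B_s\to M$ with
$$
\psi(0)=x,\qquad\tfrac12g_0\le\psi^*g\le2g_0,\qquad s\int_{\psi(B_s)}|\Rm|^2\le1 .
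$$
The supremum of these sizes is denoted by $\rho(x)$.
We put $W_\alpha=\int\rho^{-3-\alpha}$.
\end{definition}

The image of such a chart lies between $B(x,s/\sqrt2)$ and $B(x,\sqrt2s)$.
Restricting charts to smaller balls shows that $\rho$ is $2$-Lipschitz.
It scales like a length.
For $r\le\rho(x)/2$ the volume of $B(x,r)$ is comparable to $r^3$, with universal constants.
In particular, $\rho\le C$ on $\I$ and $v\ge c\min\{1,\rho/\sigma\}^3$.

By Cheeger, Gromov and Taylor \cite{CGT} there is a universal $c$ with
\begin{equation}\label{eq:CGT}
\inj(x)\ge c\,\sigma v(x),\qquad\inj(x)\ge c\min\{\rho(x),\sigma\}.
\end{equation}
Corollary~\ref{cor:pointwise} yields, for $M\in\I$ and all $j\ge0$ and $N\ge1$,
\begin{equation}\label{eq:der}
|\nabla^j\Rm|\le C\sigma^{-j-2}(1+\sigma/\rho)^{1/N}.
\end{equation}

\subsection{Large curvature forces collapse}
The last step of the next proof is the standard combination of stability and the Gauss--Bonnet theorem, as in \cite{SY}.

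\begin{theorem}\label{thm:neck}
For every $\eta\in(0,1)$ there is $\sigma_0>0$ such that each $M\in\I$ with $\sigma\le\sigma_0$ contains a point $x$ with $v(x)\le\sigma^\eta$.
\end{theorem}

\begin{proof}
Suppose that $\sigma$ is small and $v>\sigma^\eta$ everywhere.
We work with the metric $\hat g$, for which $\max|\Rm|=1$, and we replace $\mu$ by $\sigma^2\mu$.
Corollary~\ref{cor:mu} becomes
$$
\mu\le C,\quad\min\mu\le C\sigma^2,\quad\int\big((S+\mu)^2+|d\log\mu|^4\big)\le C\sigma,\quad\int|d\mu|\le C_0 .
$$
Put $\eps=\sigma^{(1-\eta)/4}$.
By Corollary~\ref{cor:pointwise} and \eqref{eq:Morrey}, the oscillations of $S$ and $\mu$ on unit balls are $\OO(\eps)$.
So is the mean of $|S+\mu|$ on unit balls.
Hence
\begin{equation}\label{eq:almosthyp}
|E|+|dS|+|\nabla^2S|+|S+\mu|\le C\eps
\end{equation}
everywhere.
In particular $\max\mu\ge4t_1$ for a universal $t_1>0$.
Fix $t_0\in(0,t_1)$ with $\log(t_1/t_0)>C_0$.
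We claim that, for small $\sigma$, every regular value $t\in[t_0,t_1]$ of $\mu$ satisfies
\begin{equation}\label{eq:area}
\area\{\mu=t\}>1/t .
\end{equation}
By the coarea formula this contradicts $\int|d\mu|\le C_0$ and proves the theorem.

Assume that \eqref{eq:area} fails, and put $w=\exp\big(\eps^{-1/2}(S+t)^2\big)\ge1$.
By \eqref{eq:almosthyp}, and since $\sigma$ is small,
\begin{itemize}
\item $w\le2$ on $\{\mu=t\}$;
\item $w\ge\sigma^{-3}$ wherever $|S+t|\ge t/8$;
\item $|d\log w|+|\nabla^2\log w|\le C\eps^{1/2}$.
\end{itemize}
Let $\Omega$ minimize $\int_{\partial\Omega}w$ among the sets of finite perimeter with
$$
\{S\le-2t\}\subset\Omega\subset\{S\le-t/4\}.
$$
The set $\{\mu>t\}$ competes, so the minimum is at most $2/t$.
We use the standard existence, density and regularity theorems for such minimizers, see \cite{Ma}.
In particular, within $\{|S+t|<3t/4\}$ the boundary $\partial\Omega$ is a smooth stable minimal surface for the metric $\tilde g=w\hat g$.

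By \eqref{eq:CGT} the balls $B(x,\sigma)$ are almost Euclidean, and $w$ is almost constant on them.
If such a ball contains a part of $\partial\Omega$ of area at least $c\sigma^2$, then
\begin{equation}\label{eq:middle}
|S(x)+t|<t/4,
\end{equation}
since otherwise $\int_{\partial\Omega}w\ge c/\sigma$.
We use this twice.

First, the $\sigma$-ball about a maximum of $\mu$ lies in $\Omega$, and the one about a minimum is disjoint from $\Omega$.
As $M$ is connected, $\Omega$ fills exactly half of some $\sigma$-ball.
By the relative isoperimetric inequality its center satisfies \eqref{eq:middle}.
So $\partial\Omega\cap\{|S+t|\le t/2\}$ is not empty.
Second, the density estimate shows that every point of this set satisfies \eqref{eq:middle}.
The set is therefore a closed surface.
Let $\Sigma$ be one of its components.
It is two-sided and orientable.

Along $\Sigma$ the sectional curvatures of $\tilde g$ equal $w^{-1}(S/6+\OO(\eps^{1/2}))$, so they lie between $-t/(4w)$ and $-t/(12w)$.
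By the Gauss equation $\Sigma$ has negative curvature, hence Euler characteristic at most $-2$.
Let $\mathrm{II}$ be the second fundamental form and $\mathbf n$ the unit normal.
Stability gives $\int_\Sigma|\mathrm{II}|^2\,d\tilde A\le-\int_\Sigma\widetilde{\Ric}(\mathbf n,\mathbf n)\,d\tilde A$.
Thus
$$
4\pi\le\int_\Sigma\Big(-\widetilde{\sec}(T\Sigma)+\frac12|\mathrm{II}|^2\Big)d\tilde A\le\frac t2\area_{\hat g}(\Sigma)\le1,
$$
which is absurd.
\end{proof}

\begin{corollary}\label{cor:lower}
For every $\alpha>1$ there are $\beta>1+\alpha$ and $\sigma_0>0$ such that $W_\alpha\ge c\,\sigma^{-\beta}$ for all $M\in\I$ with $\sigma\le\sigma_0$.
\end{corollary}

\begin{proof}
Choose $\eta\in(\frac2{1+\alpha},1)$ and take $x$ from Theorem~\ref{thm:neck}.
We measure with $\hat g$ first.
Let $y\in B(x,1)$.
The total volume $\sigma^{-3}$ is large, so there is a point $z$ at distance $2$ from $y$.
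For $s\le1$ the ball $B(y,s)$ lies in the annulus about $z$ with radii $2\pm s$.
Bishop--Gromov comparison gives
$$
\vol B(y,s)\le Cs\vol B(z,1)\le Cs\,v(x).
$$
For $s=\min\{1,\rho(y)\}$ the left side is at least $cs^3$.
Hence $\rho(y)\le Cv(x)^{1/2}$.
Returning to $g$ we find
$$
W_\alpha\ge c\,\sigma^3v(x)\big(\sigma v(x)^{1/2}\big)^{-3-\alpha}\ge c\,\sigma^{-\alpha-\eta(1+\alpha)/2}.\qedhere
$$
\end{proof}

\section{The local trace}\label{sec:trace}

\subsection{Flat limits}
We need two forms of the integral volume comparison of Petersen and Wei \cite{PW}.
In our dimension the proof is short.

\begin{lemma}\label{lem:vol}
For $0<s\le r$, for $y\in M$ and for finite $Y\subset M$ we have
\begin{align}
\vol B(y,r)&\le2(r/s)^3\vol B(y,s)+r^4\int_{B(y,r)}|\Ric|^2,\label{eq:vol1}\\
\vol\bigcup_{y\in Y}B(y,r)&\le10\,r^3\,\#Y+r^4\int|\Ric|^2.\label{eq:vol2}
\end{align}
\end{lemma}

\begin{proof}
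Consider a minimizing geodesic from $y$ of length $b\le r$.
Let $u(t)^2$ be the volume density in polar coordinates along it and put $I=\int_0^b|\Ric|^2u^2\,dt$.
Then $u''\le\frac12|\Ric|u$, so
$$
t^2(u/t)'=\int_0^t\tau u''(\tau)\,d\tau\le\tfrac12t^{3/2}I^{1/2}.
$$
Hence $u(t)^2/t^2\le2u(t')^2/t'^2+2rI$ for $t'\le t$.
Take $t'=ts/r$, multiply by $t^2$, and integrate over $t$ and all directions.
This gives \eqref{eq:vol1}.
For \eqref{eq:vol2} let $t'\to0$ and stop each geodesic where it leaves the Voronoi cell of $y$, which is star-shaped.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $(M_i,g_i,x_i)$ satisfy $\rho(x_i)\ge1$ and $\int_{B(x_i,r)}|\Rm|^2\to0$ for every $r$.
Then a subsequence converges to a complete oriented flat manifold $(X,g_X,x)$.
That is, there are smooth embeddings $\Psi_i$ of an exhaustion of $X$ into $M_i$ with $\Psi_i(x)=x_i$ and $\Psi_i^*g_i\to g_X$ in $H^2_{\rm loc}$.
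Moreover, for $y\in X$,
\begin{equation}\label{eq:rhoinj}
\inj(y)\le\liminf\rho(\Psi_i(y))\le\limsup\rho(\Psi_i(y))\le\sqrt2\inj(y).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:vol1} we have $\vol B(y,s)\ge c(r)s^3$ for $y\in B(x_i,r)$, $s\le1$ and large $i$.
Such a volume bound and an $L^2$-bound on the curvature give, at interior points, harmonic coordinates of definite size in which the metric is bounded in $H^2$.
They therefore give weak $H^2_{\rm loc}$-subconvergence, see \cite[Sec.~3]{A2}, \cite[Thm.~5.4]{P} and \cite{Y}.
Since $\Ric\to0$ in $L^2_{\rm loc}$, the limit is flat, and the elliptic equation for the metric in harmonic coordinates makes the convergence strong.

The exponential map of $X$ provides charts which prove the first inequality in \eqref{eq:rhoinj}.
Suppose that there are charts of size $s$ at $\Psi_i(y)$ for infinitely many $i$.
Then the image of a loop at $y$ of length less than $\sqrt2s$ contracts within $B(\Psi_i(y),\sqrt2s)$, so the loop is contractible in $X$.
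As $X$ is flat, $2\inj(y)\ge\sqrt2s$.
\end{proof}

\subsection{Definition and basic estimates}
Fix a nonzero radial function $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$, and write its Fourier transform as $F(|\xi|)$.
Then $F$ is an even Schwartz function whose Fourier transform is supported in $[-1,1]$.
For $T>0$ we define, in terms of integral kernels,
$$
D_T(x)=\tr F(T\sqrt{\Delta_1})(x,x)-F(T\sqrt{\Delta_0})(x,x)-2\phi(0)T^{-3}.
$$
By finite propagation speed $D_T(x)$ depends only on the metric in $B(x,2T)$.
It vanishes on $\R^3$.
Multiplying all lengths, including $T$, by $r$ multiplies it by $r^{-3}$.
For $M\in\I$ the function
\begin{equation}\label{eq:Theta}
\Theta(T):=\int D_T=\sum_{\lambda\ne0}F(T\lambda)+(b_1-1)F(0)-2\phi(0)T^{-3}
\end{equation}
does not depend on $M$.
It is bounded for $T\ge1$.

\begin{lemma}\label{lem:crude}
We have $|D_T(x)|\le C\min\{T,\rho(x)\}^{-3}$ with a universal $C$.
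\end{lemma}

\begin{proof}
Rescale so that the minimum is $1$.
For a function or $1$-form $\omega$, the Bochner and Kato inequalities give $\Delta_0|\omega|\le|\Ric||\omega|+|\Delta\omega|$ weakly.
In a chart of size $1/2$ the Ricci tensor is bounded in $L^2$, and $2>3/2$.
The local boundedness theorem \cite[Thm.~4.1]{HL} yields $|\omega(x)|\le C\|(1+\Delta)\omega\|_{L^2}$.
For an orthonormal eigenbasis $\omega_j$ with eigenvalues $\Lambda_j$ this gives $\sum_j(1+\Lambda_j)^{-2}|\omega_j(x)|^2\le C$.
Finally, $|F(T\sqrt\Lambda)|\le C(1+\Lambda)^{-2}$ for $T\ge1$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Fix $T>0$ and a closed Riemannian $3$-manifold $(M',g')$.
The map which sends $h$ to the function $D_T$ of the metric $g'+h$ extends to a smooth map from a neighborhood of $0$ in $H^2$ to $C^0(M')$.
\end{lemma}

\begin{proof}
In dimension $3$ the space $H^2$ is an algebra contained in $C^{1/2}$, and $H^1\cdot H^1\subset L^2$.
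Hence $\Delta_p:H^2\to L^2$ depends analytically on $h$.
Conjugate it with the bundle automorphism which identifies the $L^2$-products of $g'+h$ and $g'$.
We get selfadjoint operators $P$ in a fixed Hilbert space, and $G=(1+P)^{-1}:L^2\to H^2$ is analytic in $h$.

We have $F(T\sqrt P)=G\,\Phi(G)\,G$, where $\Phi\in C_c^\infty(\R)$ extends the function $t^{-2}F(T\sqrt{1/t-1})$ on $(0,1]$.
Writing $\Phi$ as a Fourier integral and using Duhamel's formula, we see that $\Phi(G)$ is a smooth function of the bounded selfadjoint operator $G$.
The kernel at $(x,x)$ is $G_x\Phi(G)G_x^*$, where $G_x$ is $G$ followed by evaluation at $x$.
Its trace and the trace for $g'+h$ differ by the ratio of the volume densities.
The assertion follows.
\end{proof}

We draw two consequences.
First, in Lemma~\ref{lem:conv} we have
\begin{equation}\label{eq:Dconv}
D_T(\Psi_i(y))\to D_T(y)\qquad\text{for all }T>0\text{ and }y\in X.
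\end{equation}
Indeed, we can embed a large compact part of $X$ isometrically in a closed manifold and cut off $\Psi_i^*g_i-g_X$.

Second, fix $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$.
Let $\K(h)$ be the value $D_1(0)$ for the metric $g_0+\chi h$ on the torus $\R^3/20\Z^3$.
Then $\K$ is smooth near $0$ in $H^2(B_4)$ and $\K(0)=0$.
If $\psi:B_4\to M$ is an embedding with $\psi^*g=g_0+h$ and $h$ is small, then $D_1(\psi(0))=\K(h)$.

\subsection{Scales below the regularity radius}

\begin{lemma}\label{lem:Lip}
There are universal constants $L$ and $C$ such that $\rho(x)>LT$ implies
$$
|D_T(x)|\le CT^{-5/2}\|\Rm\|_{L^2(B(x,5T))}.
$$
\end{lemma}

\begin{proof}
Rescale so that $T=1$.
A sequence with $\rho(x_i)\to\infty$ satisfies the hypothesis of Lemma~\ref{lem:conv}, and its limit is $\R^3$ by \eqref{eq:rhoinj}.
So for large $L$ there is an embedding $\psi:B_4\to B(x,5)$ with $\psi(0)=x$ such that $h=\psi^*g-g_0$ is as small in $H^2$ as we wish.

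The linearization of the curvature at $g_0$ is, up to an algebraic isomorphism, the operator $\inc$ in the elasticity complex
$$
H^3(B_4)\xrightarrow{\ \xi\mapsto\mathcal L_\xi g_0\ }H^2(B_4)\xrightarrow{\ \inc\ }L^2(B_4)\xrightarrow{\ \operatorname{div}\ }H^{-1}(B_4).
$$
This complex is exact \cite{AH}.
Hence $\|h'\|_{H^2}\le C\|\inc h'\|_{L^2}$ for $h'\perp\ker\inc$.
By the implicit function theorem
$$
g_0+h=(\mathrm{id}+\xi)^*g_0+h'
$$
with small $\xi\in H^3$ and small $h'\perp\ker\inc$.

The curvature and $\K$ are smooth functions of the metric in $H^2$.
Both vanish at $(\mathrm{id}+\xi)^*g_0$, first for smooth $\xi$ and then by density.
The first gives $\|h'\|_{H^2}\le C\|\Rm\|_{L^2(\psi(B_4))}$.
The second gives $|\K(h)|\le C\|h'\|_{H^2}$.
\end{proof}

We fix $L\ge30$ so large that Lemma~\ref{lem:Lip} holds and that $cL\ge5$ for the constant $c$ in \eqref{eq:CGT}.

\begin{corollary}\label{cor:good}
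For $M\in\I$ and all $T>0$ we have $\int_{\{\rho>LT\}}|D_T|\le C/T$.
\end{corollary}

\begin{proof}
We have $|\Rm|\le C(\mu+e)$ with $e=|E|+|S+\mu|$ and $\|e\|_{L^2}\le C$.
Let $\rho(x)>LT$, so that $T\le C$.
Morrey's inequality in a chart and Corollary~\ref{cor:mu} bound the oscillation of $\log\mu$ on $B(x,5T)$.
Thus
$$
|D_T(x)|\le CT^{-1}\mu(x)+CT^{-5/2}\|e\|_{L^2(B(x,5T))}.
$$
Now integrate over $\{\rho>LT\}$.
For the first term use $\int\mu\le C$.
For the second use the Cauchy--Schwarz inequality, Fubini's theorem and $\vol B(y,5T)\le CT^3$ for $y\in B(x,5T)$.
\end{proof}

We give $\nabla^i\Rm$ the weight $i+2$.

\begin{lemma}\label{lem:exp}
There are universal polynomials $P_j$, $j\ge2$, of weight $j$ in $\Rm$ and its derivatives with the following property.
For each $N\ge3$ there is $c_N\in(0,1)$ such that, for $M\in\I$, $T\le c_N\sigma$ and $\rho(x)>LT$,
\begin{equation}\label{eq:exp}
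\Big|D_T(x)-\sum_{j=2}^{N-1}T^{j-3}P_j(x)\Big|\le CT^{-3}(T/\sigma)^{N/2}.
\end{equation}
Moreover, $|P_j|\le C\sigma^{-j}(1+\sigma/\rho)$ on $M$.
The integrals $\int P_j$ are constant on $\I$, and
\begin{equation}\label{eq:Thetaexp}
\Theta(T)=\sum_{j=2}^{N-1}T^{j-3}\int P_j+\OO(T^{N-3})\qquad\text{for }T\le1.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=(T/\sigma)^{1/2}$ and rescale so that $T=1$.
By \eqref{eq:CGT} we have $\inj(x)\ge5$, and \eqref{eq:der} gives $|\nabla^i\Rm|\le C\tau^{i+2}$ on $B(x,5)$.
Hence in normal coordinates on $B_4$
$$
g=g_0+h_2+\dots+h_{N-1}+\OO(\tau^N)\qquad\text{in }C^2 .
$$
Here $h_j=\OO(\tau^j)$ is the Taylor term of degree $j$, whose coefficients are universal curvature polynomials of weight $j$.
Insert this in the Taylor expansion of $\K$ at $0$ and collect terms of equal weight.
This proves \eqref{eq:exp}.

The bound on $P_j$ follows from \eqref{eq:der}.
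For a fixed $M$ and $T\to0$, the estimate \eqref{eq:exp} holds at all points and for every $N$.
So $\Theta$ has the asymptotic expansion $\sum_jT^{j-3}\int P_j$.
Since $\Theta$ does not depend on $M\in\I$, neither do its coefficients and remainders.
\end{proof}

\section{Flat models}\label{sec:flat}

For $\alpha\in[1,2]$ we average over all scales above the regularity radius and set
$$
Z(x)=\int_{\rho(x)/L}^\infty D_T(x)\,T^{-1-\alpha}\,dT .
$$
By Lemma~\ref{lem:crude} there is a universal $C_2$ with
\begin{equation}\label{eq:Zcrude}
|Z|\le C_2\,\rho^{-3-\alpha}.
\end{equation}

\subsection{Short closed geodesics}
Let $X=\R^3/\Gamma$ be oriented and flat, and let $\tilde y$ be a lift of $y\in X$.
For $\gamma\in\Gamma$ let $\theta_\gamma\in[0,\pi]$ be its rotation angle and $d_\gamma=|\gamma\tilde y-\tilde y|$.
The method of images gives $D_T(y)=T^{-3}\sum_{\gamma\ne1}2\cos\theta_\gamma\,\phi(d_\gamma/T)$.
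Thus
\begin{equation}\label{eq:ZX}
Z_X(y):=\int_0^\infty D_T(y)\,T^{-1-\alpha}dT=m_\alpha\sum_{\gamma\ne1}\frac{2\cos\theta_\gamma}{d_\gamma^{3+\alpha}},\qquad m_\alpha=\int_0^1u^{2+\alpha}\phi(u)\,du .
\end{equation}
We put $c_1=2^{-7}m_2$ and
$$
\CC_X=\{y\in X\mid Z_X(y)\le c_1\inj(y)^{-3-\alpha}\}.
$$

\begin{lemma}\label{lem:flat}
There is a universal $C$ with the following property.
Let $X\ne\R^3$ be complete, noncompact, oriented and flat.
Let $\alpha\in[1,2]$, $x\in\CC_X$ and $\iota=\inj(x)$.
Then
$$
\int_{\CC_X}\inj^{-3-\alpha}\le C\iota^{-\alpha}\qquad\text{and}\qquad\int_{B(x,r\iota)}\inj^{-4}\ge\frac{\log r}{C\iota}\quad\text{for }r\ge C.
$$
\end{lemma}

\begin{proof}
All constants in this proof are universal.
Let $y\in X$ and normalize for the moment $\inj(y)=1$.
The orbit of $\tilde y$ is $2$-separated, so $\sum_{d_\gamma>s}d_\gamma^{-3-\alpha}\le C/s$ for $s\ge2$.
Fix $s_0\ge2$ with $2C/s_0\le2^{-6}$.
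Suppose that $\theta_\gamma<\pi/3$ whenever $d_\gamma\le s_0$.
Since some $\gamma$ has $d_\gamma=2$, \eqref{eq:ZX} then gives $Z_X(y)\ge m_\alpha(2^{-5}-2^{-6})>c_1$.
Hence, for every $y\in\CC_X$, there is $\gamma$ with
\begin{equation}\label{eq:core}
\theta_\gamma\ge\pi/3,\qquad\operatorname{dist}(\tilde y,\text{axis of }\gamma)\le d_\gamma\le s_0\inj(y).
\end{equation}
In particular, $\Gamma$ does not consist of translations.
By the classification of noncompact flat $3$-manifolds \cite[Thm.~3.5.1]{W} two cases remain.

In the first case $\Gamma$ is generated by a screw motion with translation length $\ell$.
Then $\inj\ge\ell/2$.
For each integer $Q\ge1$ one of the first $Q$ powers of the generator rotates by at most $2\pi/Q$.
At distance $s$ from the axis it moves points by at most $Q\ell+2\pi s/Q$.
Optimizing in $Q$ we get
$$
\inj\le C\big(\ell+\sqrt{\ell s}\big).
$$
By \eqref{eq:core}, both $s$ and $\inj$ are at most $C\ell$ on $\CC_X$.
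So $\iota$ is comparable to $\ell$, and the first inequality follows.
For large $r$ the ball $B(x,r\iota)$ contains the tube $\{s\le cr\ell\}$.
The second inequality follows from
$$
\int_\ell^{cr\ell}(\ell s)^{-2}\,2\pi\ell s\,ds=\frac{2\pi}\ell\log(cr).
$$

In the second case $\Gamma$ is generated by a screw motion with angle $\pi$ and translation length $\ell$, and by a translation of length $b$ perpendicular to its axis.
Then $\frac12\min\{\ell,b\}\le\inj\le\min\{\ell,b\}$.
Since \eqref{eq:core} at $x$ gives $\ell\le s_0b$, the injectivity radius is comparable to $\ell$ everywhere.
The axes of the elements with $\theta_\gamma\ne0$ project to two closed geodesics of length $\ell$, and $\CC_X$ lies within distance $C\ell$ of them.
This gives the first inequality.
The second one holds because $\vol B(x,r\iota)\ge cr\ell^3$.
\end{proof}

\subsection{Almost flat points}
We return to $M\in\I$.
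Let $\nu$ be the measure $\rho^{-3-\alpha}\,dV$, so that $W_\alpha=\nu(M)$, and put
$$
\CC=\{x\mid Z(x)<c_1\rho(x)^{-3-\alpha}\},\qquad\F_\eps=\Big\{x\Bigm|\rho(x)\le\eps,\ \ \rho(x)\int_{B(x,\rho(x)/\eps)}|\Rm|^2\le\eps\Big\}.
$$

\begin{lemma}\label{lem:cores}
For every $H>0$ there are $\alpha\in(1,2)$ and $\eps>0$, depending only on $H$, such that $\nu(\CC\cap\F_\eps)\le W_\alpha/H$.
\end{lemma}

\begin{proof}
We find $r$, $\alpha$ and $\eps$ such that
\begin{equation}\label{eq:transport}
H\,\nu\big(\CC\cap B(x,5r\rho(x))\big)\le\nu\big(B(x,r\rho(x))\big)\qquad\text{for all }x\in\CC\cap\F_\eps .
\end{equation}
The assertion then follows by applying Vitali's covering lemma to the balls $B(x,r\rho(x))$.

Let $r$ be large and choose $\alpha\in(1,2)$ with $(r+1)^{\alpha-1}\le2$.
If no $\eps$ works, there are counterexamples $x_i\in M_i$ with $\eps=1/i$.
Rescale so that $\rho(x_i)=1$ and pass to a limit $(X,x)$ by Lemma~\ref{lem:conv}.
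It is noncompact because the rescaled volumes tend to infinity.
By \eqref{eq:rhoinj} we have $1/\sqrt2\le\inj(x)\le1$.

For $y\in X$ we have $D_T(y)=0$ when $T\le2\inj(y)$.
Hence \eqref{eq:rhoinj}, \eqref{eq:Dconv}, Lemma~\ref{lem:crude} and dominated convergence give $Z(\Psi_i(y))\to Z_X(y)$.
If $\Psi_i(y)\in\CC$ for infinitely many $i$, it follows that $y\in\CC_X$.
In particular $x\in\CC_X$.

By \eqref{eq:rhoinj} and the Lipschitz property, $\rho$ is bounded below on $B(x_i,5r)$, uniformly for large $i$.
Also $\inj\le r+1$ on $B(x,r)$.
Fatou's lemma and Lemma~\ref{lem:flat} therefore give
\begin{align*}
\limsup\nu(\CC\cap B(x_i,5r))&\le\int_{\CC_X}\inj^{-3-\alpha}\le C,\\
\liminf\nu(B(x_i,r))&\ge c\,(r+1)^{1-\alpha}\int_{B(x,r)}\inj^{-4}\ge c\log r,
\end{align*}
with universal constants.
If $r$ was chosen large enough in terms of $H$, then \eqref{eq:transport} holds at $x_i$ for large $i$.
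This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:curved}
For $\alpha\in(1,2)$ and $\eps\in(0,1)$ we have $\nu(M\setminus\F_\eps)\le C\sigma^{-1-\alpha}$.
\end{lemma}

\begin{proof}
The set $\{\rho>\eps\}$ has $\nu$-measure at most $\eps^{-3-\alpha}$.
Consider the points which violate the second condition in the definition of $\F_\eps$.
They satisfy $\rho\ge c\sigma$, by $|\Rm|\le\sigma^{-2}$ and Bishop's inequality.
Let $A_s$ be the set of those with $s\le\rho<2s$, and let $Y$ be a maximal $4s/\eps$-separated subset of $A_s$.
The balls $B(y,2s/\eps)$, $y\in Y$, are disjoint, and $\int|\Rm|^2\ge\eps/(2s)$ over each of them.
Thus $\#Y\le Cs\int|\Rm|^2$.
By \eqref{eq:vol2} and Corollary~\ref{cor:mu} we get $\vol A_s\le Cs^4\sigma^{-2}$, hence $\nu(A_s)\le Cs^{1-\alpha}\sigma^{-2}$.
Since $\alpha>1$, summing over dyadic $s\ge c\sigma$ proves the lemma.
\end{proof}

\section{Compactness}\label{sec:proof}

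\begin{theorem}\label{thm:upper}
There is a universal $\alpha\in(1,2)$ such that, for every $\delta>0$ and all $M\in\I$,
$$
W_\alpha\le C_\delta\,\sigma^{-(1+\alpha)(1+\delta)} .
$$
\end{theorem}

\begin{proof}
Take $\alpha$ and $\eps<1$ from Lemma~\ref{lem:cores} with $H=2(c_1+C_2)/c_1$.
By \eqref{eq:Zcrude} and Lemmas~\ref{lem:cores} and~\ref{lem:curved},
\begin{equation}\label{eq:Zlower}
\int Z\ge c_1W_\alpha-(c_1+C_2)\,\nu(\CC)\ge\frac{c_1}2W_\alpha-C\sigma^{-1-\alpha}.
\end{equation}
On the other hand, Fubini's theorem and \eqref{eq:Theta} give
$$
\int Z=\int_0^\infty J(T)\,T^{-1-\alpha}dT,\qquad J(T):=\int_{\{\rho\le LT\}}D_T=\Theta(T)-\int_{\{\rho>LT\}}D_T .
$$
Choose $N\ge12(1+\delta)/\delta$.
We split the integral at $T_*=\tau\sigma^{1+\delta}$, where $\tau\in(0,c_N]$ will be fixed below.

By \eqref{eq:Thetaexp} and Corollary~\ref{cor:good} we have $|J(T)|\le C(1+T^{-1})$ for all $T$.
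Hence
\begin{equation}\label{eq:large}
\int_{T_*}^\infty|J(T)|\,T^{-1-\alpha}dT\le CT_*^{-1-\alpha}.
\end{equation}

For $T\le T_*$ we have $T/\sigma\le T^{\delta/(1+\delta)}$, so $(T/\sigma)^{N/2}\le T^6$.
Subtracting the integral of \eqref{eq:exp} over $\{\rho>LT\}$ from \eqref{eq:Thetaexp} leaves
$$
|J(T)|\le CT^3+\sum_{j=2}^{N-1}T^{j-3}\int_{\{\rho\le LT\}}|P_j|\le CT^3+\frac C{T\sigma^2}\int_{\{\rho\le LT\}}\Big(1+\frac\sigma\rho\Big).
$$
We integrate in $T$ first and obtain
\begin{equation}\label{eq:small}
\int_0^{T_*}|J(T)|\,T^{-1-\alpha}dT\le C+C\int_{\{\rho\le LT_*\}}\Big(\frac{\rho^2}{\sigma^2}+\frac\rho\sigma\Big)\rho^{-3-\alpha}\le C+C\tau W_\alpha .
\end{equation}
Here $C$ does not depend on $\tau$, so we can fix $\tau$ with $C\tau\le c_1/4$.
Since $W_\alpha$ is finite, the theorem follows from \eqref{eq:Zlower}, \eqref{eq:large} and \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
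Take $\alpha$ from Theorem~\ref{thm:upper} and $\beta>1+\alpha$ from Corollary~\ref{cor:lower}.
Choose $\delta>0$ with $(1+\alpha)(1+\delta)<\beta$.
The two bounds for $W_\alpha$ are incompatible for small $\sigma$.
Hence $\sigma\ge c$ on $\I$, and then $W_\alpha\le C$.

Integrating over $B(x,\rho(x)/4)$ shows $W_\alpha\ge c\rho(x)^{-\alpha}$ for every $x$.
Thus $\rho\ge c$.
By \eqref{eq:CGT} and \eqref{eq:der}, the injectivity radius is bounded below on $\I$ and all derivatives of the curvature are bounded.
Since the volume is $1$, the diameter is bounded as well.
The Cheeger--Gromov theorem, in the form of \cite{H2}, gives a smoothly convergent subsequence of every sequence in $\I$.
After passing to a further subsequence we can orient the limit so that all $\Psi_i$ preserve the orientation.

The eigenvalues of $\Delta_0$ and $\Delta_1$ depend continuously on the metric, so the limit belongs to $\I$.
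Continuity also holds for the elliptic selfadjoint operator $\left(\begin{smallmatrix}\curl&d\\d^\dagger&0\end{smallmatrix}\right)$ on $\Omega^1\oplus\Omega^0$.
Its nonzero eigenvalues are those of $\curl$ together with both square roots of the positive eigenvalues of $\Delta_0$.
Hence a prescribed signed spectrum passes to the limit too.
\end{proof}

\begin{remark}
The universal constants in Lemmas~\ref{lem:Lip} and~\ref{lem:cores} come from compactness arguments, so the resulting bounds are not explicit.
The proof also depends on the dimension being $3$.
We do not know whether Theorem~\ref{thm:main} holds for the operator $\curl$ of \cite{B} in higher odd dimensions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A1} M.~T. Anderson, \emph{Remarks on the compactness of isospectral sets in low dimensions}, Duke Math. J. 63 (1991), 699--711.

\bibitem{A2} M.~T. Anderson, \emph{Extrema of curvature functionals on the space of metrics on 3-manifolds}, Calc. Var. Partial Differential Equations 5 (1997), 199--269.

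\bibitem{AH} D.~N. Arnold and K. Hu, \emph{Complexes from complexes}, Found. Comput. Math. 21 (2021), 1739--1774.

\bibitem{Av} I.~G. Avramidi, \emph{A covariant technique for the calculation of the one-loop effective action}, Nuclear Phys. B 355 (1991), 712--754.

\bibitem{B} C. B\"ar, \emph{The curl operator on odd-dimensional manifolds}, J. Math. Phys. 60 (2019), 031501.

\bibitem{BCV} G. Bracchi, M. Capoferri and D. Vassiliev, \emph{Higher order Weyl coefficients for the operator curl}, arXiv:2607.03273.

\bibitem{BGO} T.~P. Branson, P.~B. Gilkey and B. {\O}rsted, \emph{Leading terms in the heat invariants}, Proc. Amer. Math. Soc. 109 (1990), 437--450.

\bibitem{BPP} R. Brooks, P. Perry and P. Petersen, \emph{Compactness and finiteness theorems for isospectral manifolds}, J. Reine Angew. Math. 426 (1992), 67--89.

\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 213--230.

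\bibitem{CY} S.-Y.~A. Chang and P.~C. Yang, \emph{Isospectral conformal metrics on 3-manifolds}, J. Amer. Math. Soc. 3 (1990), 117--145.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem{DT} C. De Lellis and P.~M. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012), 347--354.

\bibitem{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no.~688.

\bibitem{H1} R.~S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem{H2} R.~S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995), 545--572.

\bibitem{HL} Q. Han and F. Lin, \emph{Elliptic partial differential equations}, 2nd ed., Amer. Math. Soc., 2011.

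\bibitem{LWZ} Y. Li, Y. Wu and J. Zhou, \emph{Shortest closed geodesics on three-dimensional isospectral manifolds}, arXiv:2609.28380.

\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988), 212--234.

\bibitem{P} P. Petersen, \emph{Convergence theorems in Riemannian geometry}, in: Comparison geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 167--202.

\bibitem{PW} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997), 1031--1045.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979), 127--142.

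\bibitem{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985), 169--186.

\bibitem{W} J.~A. Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.

\bibitem{Y} D. Yang, \emph{Convergence of Riemannian manifolds with integral bounds on curvature. I}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 77--105.

\bibitem{Z} G. Zhou, \emph{Compactness of isospectral compact manifolds with bounded curvatures}, Pacific J. Math. 181 (1997), 187--200.

\end{thebibliography}

\end{document}
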